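\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\OO{\mathcal O}
\def\II{\mathcal I}
\def\JJ{\mathcal J}
\def\LL{\mathcal L}
\def\CC{\mathcal C}
\def\SS{\mathcal S}
\def\MM{\mathcal M}
\let\eps=\varepsilon
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Singularities of proper holomorphic maps]{Singularities of proper
holomorphic maps between real analytic domains of different dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a proper holomorphic map between strictly pseudoconvex domains
with real analytic boundaries in $\C^n$ and $\C^N$, $1<n\le N$, which is smooth
near one boundary point extends holomorphically across the boundary outside a
closed set of Hausdorff dimension zero. Unlike for algebraic targets, this set
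can be non-empty, and the map can be discontinuous there.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that a proper holomorphic map between domains with real analytic
boundaries is regular near one boundary point. We study how far this regularity
spreads along the boundary when the target has larger dimension and is not
assumed to be algebraic. Our main result is as follows.

\begin{thm}\label{main}
Let $D\subset\C^n$ and $D'\subset\C^N$, $1<n\le N$, be bounded strictly
pseudoconvex domains with real analytic boundaries, and let $f:D\to D'$ be a
proper holomorphic map. Suppose that $f$ is of class $C^{N-n+1}$ up to the
boundary near one point of $\partial D$. Then $f$ extends holomorphically across
every point of $\partial D$ outside a closed set of Hausdorff dimension zero.
\end{thm}

Continuation of holomorphic maps along real hypersurfaces goes back to
Poincar\'e and Alexander. In equal dimensions it was developed by Pinchuk and
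Vitushkin, and Pinchuk also treated maps into spheres of higher dimension; see
the survey \cite{PSS}. Shafikov and Verma \cite{SV} extended the theory to real
algebraic targets. They proved that if $\partial D$ is real analytic,
$\partial D'$ is real algebraic, and a proper map is smooth near one boundary
point, then the map is continuous on $\overline D$ and holomorphic near a dense
open subset of $\partial D$. If $D'$ is strictly pseudoconvex, it is holomorphic
near all of $\overline D$. Their proof uses Segre varieties of the target that
are defined on the whole projective space, and they point out that no such
continuation was known for real analytic targets of higher dimension.

The regularity theorems for real analytic targets are of a different kind.
Forstneri\v c \cite{F} and Huang \cite{H} obtained analyticity on a dense open
subset of the set where the map is already known to be smooth, respectively of
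class $C^{N-n+1}$. For later progress under such hypotheses see \cite{M1},
\cite{M2} and \cite{PS}. In Theorem~\ref{main} nothing, not even continuity, is
assumed away from one point. Some hypothesis is needed, as the irregular maps
between balls of L\o w \cite{L} and Dor \cite{D} show.

The exceptional set in Theorem~\ref{main} cannot be removed.

\begin{thm}\label{ex}
Let $n>1$ and $N=7n+3$. There exist a bounded strictly convex domain
$D'\subset\C^N$ with real analytic boundary and a proper holomorphic map
$f:\mathbb B^n\to D'$ which extends holomorphically across all points of the
sphere except two. At each of these two points the cluster set of $f$ is a closed
curve. The domain $D'$ can be taken arbitrarily close to the unit ball.
\end{thm}

Thus, of the three conclusions of \cite{SV} quoted above, continuity and
holomorphic extension everywhere are false for real analytic targets. The third
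survives, in a much stronger form, when both domains are strictly pseudoconvex.
Germs that fail to continue have been known since the work of Burns and Shnider
\cite{BuS}, but those examples come from infinite coverings and are not proper.

Theorem~\ref{main} is a consequence of a statement which is local in the source.

\begin{thm}\label{loc}
Let $D\subset\C^n$, $n>1$, be a domain, and let $M$ be a connected open subset of
$\partial D$ near which $D$ is the strictly pseudoconvex side of a real analytic
hypersurface. Let $D'$ be as in Theorem~\ref{main}, and let $f:D\to D'$ be
holomorphic with $\dist(f(z),\partial D')\to0$ as $z\to M$. Denote by
$\Sigma\subset M$ the open set across which $f$ extends holomorphically. If
$\Sigma\ne\varnothing$, then for every $\eps>0$ each compact subset of
$M\setminus\Sigma$ can be covered by $O(r^{-\eps})$ balls of radius $r$.
\end{thm}

Besides the Segre reflection of \cite{SV}, the proof uses the treatment of
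degenerate maps in \cite{F} and \cite{H}, and Pinchuk's scaling method. The
substitute for algebraicity is a uniform bound for the valency of $f$ along Segre
varieties. The space used for Theorem~\ref{ex} is modelled on Kato's construction
of surfaces containing a cycle of rational curves \cite{K}. We do not treat
propagation across Levi degenerate points of $\partial D$, and we do not know the
smallest codimension in which singular points occur.

\section{Preliminaries}

Fix $p_0\in M$ and coordinates $z=({'z},z_n)$ centred at $p_0$, in which $D$ is
given by $\rho(z,\bar z)=|{'z}|^2-2\operatorname{Re}z_n+\dots<0$. In a small
polydisc $U$ the Segre varieties are graphs,
\[
Q_w=\{z\in U:\rho(z,\bar w)=0\}=\{z_n=h({'z},\bar w)\}.
\]
We have $z\in Q_w$ if and only if $w\in Q_z$, and distinct points have distinct
Segre varieties. Let $U_1\Subset U$ be a small neighbourhood of $p_0$, and put
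$U^+=U_1\setminus\overline D$. For $w\in U^+$ the set $P_w=Q_w\cap D$ is
non-empty, relatively compact in $Q_w$, and strictly convex in the coordinates
${'z}$. Its boundary is $Q_w\cap M$.

Let $\rho'$ be a strictly plurisubharmonic real analytic defining function of
$M'=\partial D'$. For small $c>0$ its polarization is defined when $w'$ is near
$M'$ and $|z'-w'|\le c$. Put $Q'_{w'}=\{z'\in B(w',c):\rho'(z',\bar w')=0\}$. By
Taylor's formula,
\begin{equation}\label{levi}
\rho'(z',\bar z')+\rho'(w',\bar w')\ge{\rm const}\,|z'-w'|^2,\qquad z'\in Q'_{w'}.
\end{equation}
Hence there is a neighbourhood $W'$ of $M'$ such that
\begin{equation}\label{small}
Q'_{w'}\cap\overline{D'}\subset B(w',c/4),\qquad w'\in W'.
\end{equation}

Given $p_j\in M$ close to $p_0$ and $r_j\to0$, let $\Lambda_j$ be the usual
scaling maps centred at $p_j$ (see \cite{PSS}). They are polynomial automorphisms
of $\C^n$ whose first $n-1$ components are affine, and
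\[
r_j^{-2}\rho\bigl(\Lambda_j^{-1}z,\overline{\Lambda_j^{-1}w}\bigr)\to
\rho_0(z,\bar w)={'z}\cdot{'\bar w}-z_n-\bar w_n
\]
locally uniformly. The Segre varieties $Q^0_w$ of $\rho_0$ are affine
hyperplanes. Let $d$ be the Carnot--Carath\'eodory distance on $M$. By the
ball-box theorem \cite{NSW}, for $q_j\in M$ the sequence $\Lambda_jq_j$ is bounded
if and only if $d(q_j,p_j)=O(r_j)$. Two such sequences are asymptotic if and only
if their distance is $o(r_j)$.

We shall use the following known results.

\begin{enumerate}
\item[(a)] (Gabrielov \cite{Ga}.) The fibres of a relatively compact semianalytic
set under a linear projection have a bounded number of connected components.
\item[(b)] (Bishop; see \cite{C}.) A sequence of complex curves with locally
bounded areas has a subsequence converging to a complex curve or to the empty
set. Isolated intersections of the limit with a hyperplane are limits of
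intersections.
\item[(c)] (Fujiki \cite[Theorem 2]{Fu}.) Let $A$ be an effective Cartier divisor
with ideal $\II$ in a complex space $Y$, and let $s:A\to A'$ be proper and
surjective. If $\II|_A$ is $s$-ample and $R^1s_*(\II^e|_A)=0$ for all $e>0$, then
there is a proper modification $\pi:Y\to Y'$ which restricts to $s$ on $A$ and is
biholomorphic off $A$.
\item[(d)] (Grauert's comparison theorem; see \cite[Chapter III]{BS}.) If $\pi$ is
proper and $\mathcal F$ is coherent, then a formal section of $\mathcal F$ along a
fibre of $\pi$ agrees, to any prescribed order, with a section defined near that
fibre.
\item[(e)] (Rees \cite{R} and Lejeune-Jalabert--Teissier \cite{LT}.) Let $(X,0)$
be a reduced analytic germ with maximal ideal $\mathfrak m$. For every $k$ there
is $m$ such that each holomorphic germ which is $O(|x|^m)$ on $X$ lies in
$\mathfrak m^k$.
\end{enumerate}

\section{Proof of Theorem \ref{loc}}

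The plan is as follows. Along a generic Segre variety, $f$ satisfies equations
taken from a fixed finite-dimensional family, so it has bounded valency there. By
properness, $f$ is almost constant on the core of a small cell $P_w$. These two
facts allow us to continue $f$ along any line in $Q_w$, far beyond $P_w$, outside
a bounded number of small holes. Iterating, we reach the exterior of $D$ at every
scale. Finally, the Segre variety of a point of $M\setminus\Sigma$ must pass
through a hole, so at each scale there is room only for boundedly many singular
points.

\subsection{Equations along Segre varieties}

Let $e_i(z,z';\bar w,\bar w')$ be the finitely many functions obtained by
multiplying one derivative $\partial^\beta_{\bar w'}\rho'(z',\bar w')$ by at most
$N$ derivatives $\partial^\mu_{'\bar w}\bar h({'\bar w},z)$, where
$|\beta|,|\mu|\le N$. We call $(w,w')\in U^+\times W'$ \emph{reflected} if
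$f(P_w)\subset Q'_{w'}$. We call it \emph{determining} if, in addition, there are
$N$ linear combinations of the functions $e_i(\cdot,\cdot\,;\bar w,\bar w')$ which
vanish on the graph of $f|_{P_w}$ and whose Jacobian with respect to $z'$ does not
vanish identically on it.

By (a) there is a number $\nu$ with the following property. For any $(w,w')$, a
system of $N$ such linear combinations and $n-1$ affine equations in $(z,z')$ has
at most $\nu$ isolated solutions in $Q_w\times B(w',c)$.

\begin{lem}\label{gen}
Every $q\in\Sigma\cap U_1$ has a neighbourhood $V_q$ with a proper analytic subset
$Z_q$ such that $(w,f(w))$ is determining for $w\in(V_q\cap U^+)\setminus Z_q$.
\end{lem}

\begin{proof}
We follow the idea of \cite{F} and \cite{H}. On
$\MM=\{(z,\zeta):\rho(z,\zeta)=0\}$ use the coordinates $(z,{'\zeta})$, and put
$L_i=\partial/\partial\zeta_i$, $i<n$. Near $(q,\bar q)$ we have
$\rho'(f(z),\bar f(\zeta))=0$, so the pairs $(w,f(w))$ are reflected. Consider the
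covectors $L^\alpha[\rho'_{z'}(f(z),\bar f(\zeta))]$. Their span over the field of
meromorphic germs is attained for $|\alpha|\le N$ and is invariant under the
$L_i$. The reduced echelon basis of its annihilator is therefore killed by the
$L_i$. After clearing denominators, we obtain a basis of holomorphic vectors
$v_j(z)$ depending on $z$ only.

Conjugating the identity $\rho'_{z'}\cdot v_j=0$, we see that the functions
\[
L^\alpha\rho'(z',\bar f(\zeta)),\quad|\alpha|\le N,\qquad\text{and}\qquad
\rho'_{\bar w'}(z',\bar f(\zeta))\cdot\bar v_j(\zeta)
\]
all vanish for $z'=f(z)$. For fixed $\zeta=\bar w$ they are linear combinations of
the $e_i$. At a generic point $(z,\bar z)$, $z\in M$, a vector annihilated by the
$z'$-differentials of the first group lies in the span of the $v_j(z)$. If it is
also annihilated by those of the second group, it is a null vector of
$\partial\bar\partial\rho'$, and so it is zero. Thus some $N\times N$ Jacobian
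$J(z,\zeta)$ is not identically zero on $\MM$. Let $Z_q$ be the set of $w$ for
which $J(\cdot,\bar w)$ vanishes identically on $Q_w$.
\end{proof}

A \emph{determining curve} is a connected Riemann surface $R$ with a holomorphic
map $(a,a'):R\to U^+\times W'$ such that $a$ is non-constant and uncountably many
points of $R$ are determining. By Lemma~\ref{gen}, such curves exist arbitrarily
near any point of $\Sigma\cap U_1$.

\begin{lem}\label{prop}
All points of a determining curve are reflected, and all but countably many are
determining. Near each $u_0\in R$ there are $N$ combinations of the $e_i$, with
coefficients holomorphic in $\bar u$, which vanish on the graph of $f|_{P_{a(u)}}$
and whose Jacobian there is not identically zero in $(z,\bar u)$.
\end{lem}

\begin{proof}
By \eqref{small} and the connectedness of $P_w$, the inclusion
$f(P_w)\subset Q'_{w'}$ holds as soon as it holds on an open subset of $P_w$.
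Hence the reflected points form a closed analytic subset of $R$, which must be
$R$.

The combinations that vanish on the graph form the kernel of the matrix of Taylor
coefficients of the functions $e_i(z,f(z);\overline{a(u)},\overline{a'(u)})$ at a
fixed value of ${'z}$. This matrix is holomorphic in $\bar u$ near $u_0$. By
Cramer's rule there are vectors, holomorphic in $\bar u$, which lie in the kernel
and span it for $u\ne u_0$. Either some $N$ of them have a Jacobian that is not
identically zero, or no $u\ne u_0$ near $u_0$ is determining. In the first case
all but countably many $u$ near $u_0$ are determining. The two alternatives define
disjoint open subsets of $R$, and the first is non-empty.
\end{proof}

\subsection{Extension across a boundary point}

The next lemma plays the role of the Cima--Suffridge theorem \cite{CS} for
rational maps between balls.

\begin{lem}\label{set}
Let $U_p$ be a small ball about $p\in M$, and let $B'\subset\C^N$ be a ball with
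$f(D\cap U_p)\Subset B'$. If the graph of $f$ over $D\cap U_p$ lies in an analytic
set $X\subset U_p\times B'$ of pure dimension $n$, then $p\in\Sigma$.
\end{lem}

\begin{proof}
We may assume that $X$ is irreducible. Write its points as $x=(\pi x,x')$. The
projection $\pi$ is locally biholomorphic off an analytic subset of dimension less
than $n$. The image of this subset misses a dense subset of $M\cap U_p$. At a
point of the latter, the cluster set of $f$ is connected and lies in a discrete
fibre, so $f$ extends holomorphically. Thus there are $q_j\in\Sigma$ with
$(q_j,f(q_j))\to x_0=(p,p')$. Replace $X$ by an irreducible component of its germ
at $x_0$ that contains the germs of the graph at infinitely many $q_j$. Put
\[
\Xi=\{(x,\bar y)\in X\times\overline X:\rho(\pi x,\overline{\pi y})=0\}.
\]
This germ has pure dimension $2n-1$. Let $\Xi_0$ be the union of its components on
which $\rho'(x',\bar y')=0$. Then $\Xi_0$ is non-empty and is invariant under
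$(x,\bar y)\mapsto(y,\bar x)$.

Let $X_p=\pi^{-1}(p)$. We claim that if $y_0\in X_p$ and $(x_0,\bar y_0)\in\Xi_0$,
then $(x,\bar y_0)\in\Xi_0$ for all $x\in X_p$ near $x_0$. No component of $\Xi$
projects into a proper analytic subset of the second factor. Hence there is a
holomorphic disc $(x(u),\bar y(u))$ in $\Xi_0$, centred at $(x_0,\bar y_0)$, such
that for $u\ne0$ the point $y(u)$ is a regular point of $X$ outside
$\pi^{-1}(Q_p)$. The set $X^*=\{(x,u):(x,\bar y(u))\in\Xi_0\}$ has dimension at
least $n$ at $(x(u),u)$ for $u\ne0$, and therefore at $(x_0,0)$. Over $X_p$ it is
contained in $\{u=0\}$. So its germ at $(x_0,0)$ is finite over the irreducible
germ $X$, and must project onto it. The claim follows.

Apply the claim with $y_0=x_0$, use the symmetry of $\Xi_0$, and apply the claim
again. If $X_p$ contained a holomorphic disc through $x_0$, we would obtain
$\rho'(x',\bar y')=0$ for all $x,y$ in a smaller disc. That disc would lie in
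$\{p\}\times M'$, which is impossible. Hence $\pi$ is a finite branched covering
near $x_0$. Denote its branch locus by $\Delta$.

Now $\Xi$ is a finite covering of $\MM$, branched over the hypersurfaces
$\{z\in\Delta\}$ and $\{\bar\zeta\in\Delta\}$. These have no common component,
because $n>1$ and distinct points have distinct Segre varieties. The local
fundamental group of their complement is generated by meridians. A meridian of
either hypersurface acts trivially on the other factor of the fibre. So the
monodromy group is the product of its actions on the two factors. Both actions are
transitive, since $X$ is irreducible and both projections of $\MM$ to $\C^n$ are
submersions. Thus $\Xi$ is irreducible, and $\Xi=\Xi_0$.

It follows that any two points $x,y\in X$ over the same point of $M$ satisfy
$x',y'\in M'$ and $x'\in Q'_{y'}$. By \eqref{levi}, $x=y$. So the covering has one
sheet, and $X$ is the graph of a holomorphic map extending $f$.
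\end{proof}

\begin{lem}\label{hit}
Let $R$ be a determining curve and $p\in M$. If $Q_p$ meets $a(R)$ but does not
contain it, then $p\in\Sigma$.
\end{lem}

\begin{proof}
Let $a(u_0)\in Q_p$. Near $(p,\bar u_0)$, the $n$-dimensional manifold
$G=\{(z,\bar u):z\in Q_{a(u)}\}$ is a finite branched covering of a ball $U_p$. By
\eqref{small}, $f(D\cap U_p)\Subset B'=B(a'(u_0),c/2)$. The equations of
Lemma~\ref{prop} define an analytic subset of $G\times B'$. Their Jacobian is
non-zero on a dense subset of the graph of $f$ over $\{z\in D\}$, so this graph
lies in components of dimension $n$. Project these components to $U_p\times B'$
and apply Lemma~\ref{set}.
\end{proof}

\subsection{Continuation along a Segre variety}

Consider a sequence of scaling maps $\Lambda_j$ with centres in a compact subset
of $U_1$. We pass to subsequences freely. A point $w$ is \emph{exterior} if
$\rho_0(w,\bar w)>0$. An exterior point $w$ is \emph{attained} if there are
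determining curves $R_j$ and points $w_j\in a_j(R_j)$ with $\Lambda_jw_j\to w$. Put
$K=N\nu$.

\begin{lem}\label{holes}
Let $w$ be attained, and let $\ell\subset Q^0_w$ be a complex line meeting
$\{\rho_0<0\}$. Along a subsequence there is a set $E\subset\ell$ of at most $K$
points such that the following holds for each exterior point
$b\in\ell\setminus E$.
\begin{enumerate}
\item[(i)] The point $b$ is attained.
\item[(ii)] If $q_j\in M$, $\Lambda_jq_j\to q$ and $Q^0_q\cap\ell=\{b\}$, then
$q_j\in\Sigma$ for large $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Cover $\Sigma\cap U_1$ by countably many of the sets $V_q$ of Lemma~\ref{gen}.
Only countably many Segre varieties have an open piece in one of the corresponding
sets $Z_q$. Moving $w_j$ slightly along $R_j$, we may assume that $Q_{w_j}$ is not
one of them, and that $(w_j,w_j')$ is a determining point of $R_j$.

In the scaled coordinates, let $\ell_j\to\ell$ be curves in $Q_{w_j}$ lying over
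affine lines in the ${'z}$-space. We identify $\ell_j$ with an increasingly large
disc in $\ell$ by means of an affine function of ${'z}$. Choosing the lines
generically, we arrange that $\ell_j$ meets the sets $Z_q$ and the set
$\bigcap_uQ_{a_j(u)}$ in countably many points. We also arrange that the Jacobian
in the definition of a determining point does not vanish identically over
$\ell_j\cap D$.

Let $\Gamma_j\subset\ell_j\times B(w'_j,c)$ be the irreducible component of the
solution set of the $N$ equations which contains the graph of $f$ over
$\ell_j\cap D$. It is a curve. By the choice of $\nu$, each non-constant
coordinate function on $\Gamma_j$ takes a generic value at most $\nu$ times. Hence
the areas of the $\Gamma_j$ are locally bounded.

The maps $f\circ\Lambda_j^{-1}$ subconverge on $\{\rho_0<0\}$ to a holomorphic map
into $M'$, that is, to a constant $p'$. We may assume that $w'_j\to w'$, and then
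$|p'-w'|\le c/4$ by \eqref{small}. By (b), the $\Gamma_j$ subconverge in
$\ell\times B(w',c/2)$ to a curve $\Gamma$, which contains $\ell\times\{p'\}$.

Let $E$ be the set of $b\in\ell$ such that $(b,p')$ lies on another component of
$\Gamma$. On such a component some coordinate $z'_i$ is non-constant. If this
occurred for the same $i$ at more than $\nu$ points of $E$, then by (b) the
function $z'_i$ would take a generic value close to $p'_i$ more than $\nu$ times
on $\Gamma_j$. So $E$ has at most $K$ points.

Let $G\subset\ell$ be a large disc with small closed discs about the points of $E$
removed. Since $\ell\cap\{\rho_0<0\}$ is a round disc, we may assume that for large
$j$ the parts $G_j^-$ and $G_j^+$ of $G$ inside and outside $\overline D$ are
connected. For a small ball $B'\subset W'$ about $p'$ we have
$\Gamma\cap(\overline G\times\overline{B'})=\overline G\times\{p'\}$. Therefore
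$\Gamma_j\cap(G\times B')$ is a finite branched covering of $G$ for large $j$. By
connectedness it contains the graph of $f$ over $G_j^-$.

Choose a point of $\ell_j\cap M$ over $G$ which is not in $\bigcap_uQ_{a_j(u)}$. By
Lemma~\ref{hit} it belongs to $\Sigma$. Near it the graph of $f$ continues inside
$\Gamma_j$ over $G_j^+$, and by Lemma~\ref{gen} it has uncountably many
determining points there. The normalization of the corresponding component of
$\Gamma_j\cap(G_j^+\times B')$ is thus a determining curve, and it covers
$G_j^+$. This proves (i). In (ii), $Q_{q_j}$ meets $\ell_j$ at an isolated point
near $b$, so Lemma~\ref{hit} applies to this new curve.
\end{proof}

\subsection{Counting singular points}

Assume now that $p_0\in\overline\Sigma$. Call $w\in U^+$ \emph{reached} if it lies
in $a(R)$ for some determining curve $R$. Write $\rho(w)=\rho(w,\bar w)$, and let
$\Pi w$ be the point of $M$ nearest to $w$.

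There is a constant $C$ such that for every reached $w$ close to $p_0$, with
$\rho(w)<1/C$, there is a reached $\tilde w$ satisfying
\begin{equation}\label{grow}
2\rho(w)\le\rho(\tilde w)\le C\rho(w),\qquad
d(\Pi w,\Pi\tilde w)\le C\rho(w)^{1/2}.
\end{equation}
Otherwise we could take a sequence of counterexamples $w_j$, with $C\to\infty$,
and scale at $\Pi w_j$ with $r_j^2=\rho(w_j)$. Since $\rho_0\to+\infty$ along
$\ell$, Lemma~\ref{holes}(i) would give an attained point with $\rho_0>2$, a
contradiction.

Let $p\in\overline\Sigma$ be close to $p_0$, and let $r$ be small. Start with a
reached point very near $p$ and iterate \eqref{grow}. Summing a geometric series,
we find a reached point $w$ with
\begin{equation}\label{scale}
r^2\le\rho(w)\le Cr^2,\qquad d(\Pi w,p)\le C'r.
\end{equation}

\begin{lem}\label{count}
For every $\theta>0$ there is $r_0>0$ with the following property. If
$p\in\overline\Sigma$ is close to $p_0$ and $r<r_0$, then the $d$-ball $B_d(p,r)$
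does not contain $K+1$ points of $M\setminus\Sigma$ at mutual distances at least
$\theta r$.
\end{lem}

\begin{proof}
Suppose that there are such configurations $q_j^0,\dots,q_j^K$ in $B_d(p_j,r_j)$,
with $r_j\to0$. After scaling they converge to distinct points $q^0,\dots,q^K$ of
$\{\rho_0=0\}$. By \eqref{scale} some point is attained.

Let $Z$ be the union of the hyperplanes $Q^0_{q^i}$, the lines
$\{{'w}={'q^i}\}$, and the complex lines joining pairs of the $q^i$. It is a proper
algebraic subset of $\C^n$. Lemma~\ref{holes}(i) gives infinitely many attained
points, and the Segre hyperplane of one of them is not contained in $Z$. Applying
the lemma to a generic line in that hyperplane, we obtain an attained point
$w\notin Z$.

The sets $Q^0_{q^i}\cap Q^0_w$ are then distinct non-empty hyperplanes in $Q^0_w$.
They consist of exterior points, because $q^i$ is the only non-exterior point of
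$Q^0_{q^i}$ and $q^i\notin Q^0_w$. A generic line $\ell\subset Q^0_w$ through
$\{\rho_0<0\}$ meets them in $K+1$ distinct points. One of these is not in $E$,
which contradicts Lemma~\ref{holes}(ii).
\end{proof}

We can now finish the proof. Suppose that $q\notin\overline\Sigma$ is very close
to $p_0$. Let $p$ be a nearest point of $\overline\Sigma$, and put $r=2d(p,q)$. The
geodesic from $q$ to $p$ contains $K+1$ points outside $\Sigma$ at mutual distances
at least $r/(2K+2)$, contrary to Lemma~\ref{count}. Hence $\overline\Sigma$ is open
in $M$, and so $\overline\Sigma=M$.

By Lemma~\ref{count}, for small $r$ the set $B_d(p,r)\setminus\Sigma$ is covered by
$K$ balls of radius $\theta r$. Iterating, it is covered by $K^m$ balls of radius
$\theta^mr$ for every $m$. The number $K$ does not depend on $\theta$, and $d$
dominates the Euclidean distance. Taking $\theta$ with $K\le\theta^{-\eps}$
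completes the proof of Theorem~\ref{loc}.

\section{Proof of other results}

\subsection{Proof of Theorem \ref{main}}

By \cite{H}, a CR map of class $C^{N-n+1}$ between strictly pseudoconvex real
analytic hypersurfaces extends holomorphically near each point of a dense open
subset. Hence $\Sigma\ne\varnothing$. Since $D$ is pseudoconvex and $n>1$, its
boundary is connected, and Theorem~\ref{loc} applies with $M=\partial D$.

\subsection{Proof of Theorem \ref{ex}: the building blocks}

We realize the ball as the Siegel domain
\[
\Omega=\{(z,w)\in\C^{n-1}\times\C:w+\bar w>z\cdot\bar z\}.
\]
The image of its boundary will resemble an infinite chain of small spheres, the
$k$-th of size $t_k$. Spheres whose indices agree modulo $7$ will share
coordinates. This creates errors in the equation of the unit sphere, and we shall
absorb them into the higher order terms of the defining function of $D'$. From now
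on, subscripts denote positions in the chain.

Let $\lambda=(t,s)\in\C\times\C^3$, where $s=(s',s'')\in\C^2\times\C$. Put
$r^2=t^2+s''^2$, and let $R_t$ be the rotation by the angle $t$. Define a germ of
biholomorphism at $0$ by
\[
T(t,s',s'')=\Bigl(\frac t\kappa,\ R_ts',\ \frac{s''+r^2t}\kappa\Bigr),\qquad
\kappa=(1+2ts''+r^2t^2)^{1/2}.
\]
It preserves $r^2$ and $\tau^2=t^2+s\cdot s$. All components of $T-{\rm id}$ are
divisible by $t$ and vanish to second order, and the first is divisible by $t^2$.
Put $\lambda_k=(t_k,s_k)=T^k\lambda$ for $k\in\Z$. Since $T$ increases $s''/t$ by
$r^2$, for real $\lambda$ with $t>0$ we have
\begin{equation}\label{tk}
t_k=r\bigl(1+(s''/t+kr^2)^2\bigr)^{-1/2}\sim(r|k|)^{-1},\qquad k\to\pm\infty.
\end{equation}

Put $\delta_k=t_k^2$, $(z_0,w_0)=(z,w)$ and
$(z_{k+1},w_{k+1})=(z_k/\delta_k,w_k/\delta_k^2)$. Define
\[
\chi_k=\frac{w_k}{1+w_k},\qquad\xi_k=\chi_{k+1}-\chi_k,\qquad
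\eta_k=\frac{z_k}{1+w_k}.
\]
Let $\gamma$ be the substitution that raises all subscripts by one. For $k<l$ and
$\eps=\delta_k\cdots\delta_{l-1}$ we have $z_k=\eps z_l$ and $w_k=\eps^2w_l$. Hence
\begin{gather}
\chi_k(1-\chi_l)=\frac{\eps^2}{1-\eps^2}(\xi_k+\dots+\xi_{l-1}),\label{id1}\\
\eta_k(1-\chi_l)=\eps(1-\chi_k)\eta_l,\qquad
\chi_k\eta_l=\eps\,\eta_k\chi_l.\label{id2}
\end{gather}
Now let $\bar z,\bar w$ be independent variables subject to
$z\cdot\bar z=w+\bar w$. Define $\bar\chi_k,\bar\xi_k,\bar\eta_k$ using the same
$\lambda$. Then, for $k\le l$,
\begin{equation}\label{id3}
\chi_k(1-\bar\chi_l)=\eps\,\eta_k\cdot\bar\eta_l-\eps^2(1-\chi_k)\bar\chi_l.
\end{equation}

We would like to use as coordinates the $7n+3$ components of
$\hat Z=(\hat x,\hat y,\hat S)$, where for $j\in\Z/7$
\[
\hat x_j=\sum_{k\equiv j}t_k\xi_k,\qquad\hat y_j=\sum_{k\equiv j}t_k\eta_k,\qquad
\hat S=\sum_ks_k\xi_k=s+\sum_k(s_k-s)\xi_k.
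\]
As functions of the complex parameter $\lambda$ these series are only formal. Our
first task is to replace them by convergent ones.

\subsection{Convergent coordinates}

Let $\tilde C=\bigcup_{k\in\Z}C_k$ be a chain of projective lines, where $w_k$ is
the coordinate on $C_k$, and the point $w_k=0$ is identified with
$w_{k+1}=\infty$. We define a germ $\tilde Y$ of a complex space along $\tilde C$.
Near the node $C_k\cap C_{k+1}$ it is
\[
\{(u,v,\lambda):uv=\delta_k^2\},\qquad u=w_k,\quad v=1/w_{k+1}.
\]
Near the other points of $C_k$ it is a manifold with coordinates
$(w_k,\theta_k,s)$, where $t=(1+w_k)\theta_k$. Thus $\tilde Y$ is the standard
smoothing of the chain, blown up along the sets $\{t=0,\ w_k=-1\}$.

The substitution $\gamma$ is an automorphism of this germ which shifts the chain.
Identifying the ends of a piece of length $7$ by $\gamma^7$, we obtain a complex
space $Y$ containing a cycle $C$ of seven lines. The equations $t=0$ near the
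nodes, and $\theta_k=0$ elsewhere, define a Cartier divisor $A$ with ideal $\II$.
Since $T$ fixes $\{t=0\}$ pointwise, we may assume that $A=C\times\Delta$, where
$\Delta$ is a ball in the $s$-space. The ideal of $C$ is $\JJ=\II+(s)$.

The functions $t\chi_l$, $t(1-\chi_l)$ and $t\xi_l$ are sections of $\II$ on
$\tilde Y$. On $C_k$ the line bundle $\II|_C$ has degree one, and its sections are
spanned by $t\xi_{k-1}=\theta_kw_k$ and $t\xi_k=\theta_k$. The other $t\xi_l$
vanish there as sections of $\II|_C$. The dualizing sheaf of $C$ is trivial, so
$H^1(C,\II^e|_C)=0$ for $e>0$. By (c), $A$ can be contracted onto $\Delta$. In
particular, $C$ is a fibre of a proper holomorphic map.

For the moment treat $z$ as a scalar. Let $\LL$ be the $\OO$-module of functions
linear in $z$ generated by the $t\eta_l$. Near a point of $C_k$ other than a node
it is generated by $t\eta_k$, and the remaining $t\eta_l$ lie in $\II\LL$. Near
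$C_k\cap C_{k+1}$ it is generated by $t\eta_k$ and $t\eta_{k+1}$. There
\eqref{id2} shows that $v\,t\eta_k$ and $u\,t\eta_{k+1}$ lie in $\II\LL$. Thus
$\LL$ is coherent and torsion free, it descends to $Y$, and
\begin{equation}\label{L}
\LL/\II\LL=\bigoplus_k\OO_{C_k\times\Delta}\cdot t\eta_k.
\end{equation}
Near any point of $\tilde C$ there is $l_0$ such that
\begin{equation}\label{decay}
t\xi_l\in t^{|l|-l_0}\II,\qquad t\eta_l\in t^{|l|-l_0}\LL,\qquad|l|\ge l_0.
\end{equation}
So $\hat x_j$ and $\hat S$ are formal functions on $Y$ along $C$, and $\hat y_j$ is
a formal section of $\LL$. Moreover $\hat S\equiv s$ modulo $\JJ^2$.

\begin{lem}\label{conv}
Near $C$ there are holomorphic functions $x_j$, $S$ generating $\JJ$, and sections
$y_j=h_jz$ generating $\LL$, such that $Z=(x,y,S)$ equals $\Psi(\hat Z)$ for a
formal map $\Psi$ tangent to the identity.
\end{lem}

\begin{proof}
The sheaf $\JJ^m/\JJ^{m+1}$ is the direct sum of the sheaves $s^\beta\II^e|_C$ with
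$|\beta|+e=m$. The sections of $\II^e|_C$ are spanned by the monomials
$\hat x_{j-1}^i\hat x_j^{e-i}$. Indeed, pure powers match the values at the nodes,
and mixed monomials span the sections vanishing at the nodes. By \eqref{L}, the
sections of $\JJ^m\LL/\JJ^{m+1}\LL$ are spanned in the same way by the products
$\hat S^\beta\hat y_j\hat x_{j-1}^i\hat x_j^{e-i}$. By successive approximation,
every formal section of $\JJ^m$ is a power series of order at least $m$ in
$(\hat x,\hat S)$. Every formal section of $\JJ^m\LL$ is a combination of the
$\hat y_j$ with such coefficients.

By (d) we can choose convergent $x,S,y$ which agree with $\hat x,\hat S$ modulo
$\JJ^2$ and with $\hat y$ modulo $\JJ\LL$. They have the required properties.
\end{proof}

From now on $y_j=h_jz$ takes values in $\C^{n-1}$, so $Z$ has $N=7n+3$ components.
The equations defining $Y$ have real coefficients, so complex conjugation acts on
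$Y$. Let $\bar Z$ be the holomorphic map conjugate to $Z$, and put $F=(Z,\bar Z)$.

Let $\SS^\circ\subset\tilde Y\times\tilde Y\times\C^{14(n-1)}$ be the set of points
$(b,\bar b,y,\bar y)$ with the following properties. The points $b$ and $\bar b$
have the same parameter $\lambda$, with $t\ne0$. Further, $y_j=h_j(b)z$ and
$\bar y_j=\bar h_j(\bar b)\bar z$ for some $z,\bar z$ with
$z\cdot\bar z=w+\bar w$. Denote by $\SS$ the germ of its closure along
$\tilde C\times\tilde C\times\{0\}$.

\begin{lem}\label{image}
The germ $\SS$ is analytic, and $\SS\cap(\tilde C\times\tilde C\times\{0\})$ is
compact modulo $\gamma^7$. The image of $\SS$ under $(F,\tau^2)$ is an analytic
germ $\SS'$ at $0\in\C^{2N+1}$.
\end{lem}

\begin{proof}
Where $t\ne0$, the $h_j$ are holomorphic and have no common zero. There
$\SS^\circ$ is defined by $\lambda(b)=\lambda(\bar b)$ and
\[
h_iy_j=h_jy_i,\qquad\bar h_i\bar y_j=\bar h_j\bar y_i,\qquad
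y_i\cdot\bar y_j=(w+\bar w)h_i\bar h_j.
\]
These equations become holomorphic after multiplication by a power of $t$. Hence
$\SS$ is analytic.

Near a point of $C_k$ we have $|t|^4\lesssim|w_k|\lesssim|t|^{-4}$. If $y$ is
bounded, then so is $t\eta_k$, and thus $|z_k|\lesssim|t|^{-5}$. The same bounds
hold for $\bar w_l,\bar z_l$ when $\bar b$ is near $C_l$. For $l>k$ the equation
$w_k=\eps z_k\cdot\bar z_l-\eps^2\bar w_l$, with $|\eps|\asymp|t|^{2(l-k)}$, now
gives
\[
|t|^4\lesssim|t|^{2(l-k)-10}+|t|^{4(l-k)-4}.
\]
For small $t$ this forces $l-k\le7$. The case $l<k$ is symmetric, and compactness
follows.

So $\SS$ descends to an analytic germ along a compact subset of
$Y\times Y\times\C^{14(n-1)}$. That subset is the zero fibre of $(F,\tau^2)$. The
map is therefore proper on a suitable neighbourhood, and Remmert's theorem
applies.
\end{proof}

\subsection{The equation of the target}

We first find a formal equation.

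\begin{lem}\label{formal}
For every $m\ge3$ there is a polynomial $\Phi_m=Z\cdot\bar Z+O(3)$ such that
$\tau^2-\Phi_m(F)=O(|F|^m)$ on $\SS$.
\end{lem}

\begin{proof}
We call $\chi_k$, $1-\chi_k$, $\xi_k$, the components of $\eta_k$, and their barred
versions \emph{basic functions}. Their \emph{ranges} are $(-\infty,k]$,
$[k,\infty)$, $[k,k+1]$ and $\{k\}$ respectively. Those with bounded range are
\emph{anchors}. A \emph{term} is a product
\[
\omega=g(\lambda)B_1\cdots B_e
\]
of basic functions $B_i$, at least one of which is an anchor, and a holomorphic
germ $g$ divisible by $t^e$. Its \emph{order} is the vanishing order of $g$ at $0$.

By Lemma~\ref{conv}, near each point of $\SS$ over $F=0$ we have $\lambda=O(|F|)$
and $tB=O(|F|)$ for every basic function $B$. So a term of order $m$ is
$O(|F|^m)$. All series below are understood as asymptotic series in $|F|$ on
$\SS^\circ$, near each such point. By \eqref{decay} this applies to the
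\emph{orbit sum} $\langle\omega\rangle=\sum_{i\in\Z}\gamma^{7i}\omega$. Let $\CC_m$
be the space of series $\sum_\mu\langle\omega_\mu\rangle$ in which the orders of
the $\omega_\mu$ are at least $m$ and tend to infinity.

\smallskip
\emph{Step 1. If a term of order $m$ has two factors whose ranges are at distance
at least $3e$, $e\ge1$, then it is a finite sum of terms of order at least
$m+2e$.}

Let the factors be $P$ and $Q$. Let $k$ be the right end of the range of $P$, and
let the range of $Q$ lie in $[k+3e,\infty)$. Let $\alpha$ be $\chi_{k+e}$, barred
if $P$ is, and let $\beta$ be $\chi_{k+2e}$, barred if $Q$ is. Then
\[
PQ=[P(1-\alpha)]\,Q+P\alpha\,[\beta Q]+PQ\,[\alpha(1-\beta)].
\]
Rewrite the brackets by \eqref{id1}--\eqref{id3}, expressing $\xi$ as a difference
of two $\chi$'s where necessary. Each bracket becomes a sum of products of at most
two basic functions, with coefficients divisible by $t^{2e}$. The number of factors
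thus grows by at most two. The first two brackets produce an anchor, and the third
summand retains all the original factors. This proves the assertion.

\smallskip
\emph{Step 2. For each term $\omega$ of order $m$ there is a homogeneous polynomial
$P$ of degree $m$ with $\langle\omega\rangle-P(\hat Z,\bar{\hat Z})\in\CC_{m+1}$.}

Multiplying an orbit sum by a coordinate and regrouping gives
\[
\langle\omega\rangle\hat x_j=\sum_{l\equiv j}\langle\omega t_l\xi_l\rangle,\qquad
\langle\omega\rangle\hat S=\langle\omega s\rangle+
\sum_l\langle\omega(s_l-s)\xi_l\rangle,
\]
and similarly for the other coordinates. By Step 1, multiplication by a coordinate
maps $\CC_m$ into $\CC_{m+1}$. Suppose that $\omega$ has an anchor with subscript
$k$. Of the subscripts $l\equiv j$, exactly one satisfies $|l-k|\le3$, and the
others fall under Step 1. Hence, modulo $\CC_{m+2}$,
\begin{equation}\label{mult}
\langle\omega\rangle\hat x_l\equiv\langle\omega t\xi_l\rangle,\quad
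\langle\omega\rangle\hat y_l\equiv\langle\omega t\eta_l\rangle\quad(|l-k|\le3),
\qquad\langle\omega\rangle\hat S\equiv\langle\omega s\rangle.
\end{equation}
The same holds for the barred coordinates.

Working modulo $\CC_{m+1}$, we may assume that $g$ is a monomial. For each factor
$t$ in excess of the number of basic factors, insert
\[
1=\chi_{k-3}+\xi_{k-3}+\dots+\xi_{k+3}+(1-\chi_{k+4}).
\]
Likewise write each factor $\chi_l$ with $l>k-3$ as $\chi_{k-3}$ plus a sum of
$\xi$'s, and each $1-\chi_l$ with $l<k+4$ as $1-\chi_{k+4}$ plus such a sum. Discard
the terms to which Step 1 applies. What remains is a combination of products
$s^\beta\prod(tB_i)$, where the $B_i$ are anchors with subscripts within $3$ of
$k$, and $B_1$ is the original anchor. Now $\langle tB_1\rangle$ is congruent to a
coordinate modulo $\CC_2$, and induction using \eqref{mult} completes the step.

\smallskip
\emph{Step 3. We have $\tau^2-\hat Z\cdot\bar{\hat Z}\in\CC_3$.}

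Since $\sum\xi_k=\sum\bar\xi_l=1$ and $\tau^2=t_k^2+s_k\cdot s_k$ for all $k$,
\[
\tau^2-\hat S\cdot\bar{\hat S}=\frac12\sum_{k,l}
\bigl(t_k^2+t_l^2+(s_k-s_l)\cdot(s_k-s_l)\bigr)\xi_k\bar\xi_l.
\]
Modulo $\CC_3$, the coefficient of $\xi_k\bar\xi_l$ may be replaced by
$t_{\min(k,l)}^2$. Summing over the larger index, we get
\[
\sum_kt_k^2\bigl[\xi_k\bar\xi_k+\xi_k(1-\bar\chi_{k+1})+
\bar\xi_k(1-\chi_{k+1})\bigr].
\]
Apply \eqref{id3} to the pairs $(k+1,k+1)$ and $(k,k+1)$, and add the conjugate
identities. This gives
\begin{multline*}
\xi_k(1-\bar\chi_{k+1})+\bar\xi_k(1-\chi_{k+1})\\
=\eta_{k+1}\cdot\bar\eta_{k+1}-
\frac{\delta_k(\eta_k\cdot\bar\eta_{k+1}+\bar\eta_k\cdot\eta_{k+1})
-\delta_k^2(\xi_k+\bar\xi_k)}{1+\delta_k^2}.
\end{multline*}
So the sum is congruent to $\sum_kt_k^2(\xi_k\bar\xi_k+\eta_k\cdot\bar\eta_k)$. By
\eqref{mult} this is congruent to
$\sum_j(\hat x_j\bar{\hat x}_j+\hat y_j\cdot\bar{\hat y}_j)$, as required.

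\smallskip
Starting from Step 3 and applying Step 2 in degrees $3,4,\dots$, we express
$\tau^2$ as a formal series $\hat Z\cdot\bar{\hat Z}+O(3)$. Substitute
$\hat Z=\Psi^{-1}(Z)$ and truncate. The resulting estimate holds near each point of
the zero fibre, and so near all of it by Lemma~\ref{image}.
\end{proof}

Denote by $\varrho$ the last coordinate in $\C^{2N+1}$. By Lemma~\ref{formal} and
(e), for large $m$ the function $\Phi_m-\varrho$ agrees on $\SS'$ with a
holomorphic germ of order at least three. Thus $\SS'$ lies in a hypersurface
$Z\cdot\bar Z-\varrho+O(3)=0$. Solving for $\varrho$, we obtain a
\emph{convergent} series $\Phi=Z\cdot\bar Z+O(3)$ such that
\begin{equation}\label{target}
\Phi(Z,\bar Z)=\tau^2\quad\text{on }\SS.
\end{equation}
We shall use \eqref{target} only at points where $\bar Z$ is the conjugate of $Z$
and $\tau$ is real. So we may replace $\Phi$ by its real part. It is strictly
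convex on a fixed ball about the origin.

\subsection{The map}

Fix a small real $\lambda$ with $t>0$ and $s'\ne0$. All $\lambda_k$ are then real,
with $|\lambda_k|=\tau$. Let $D'$ be the set $\{\Phi<\tau^2\}$ in the fixed ball. It
is strictly convex with real analytic boundary, and $\tau^{-1}D'$ tends to the unit
ball as $\tau\to0$.

For $w\ne0$ with $\operatorname{Re}w\ge0$, choose $k=k(w)$ such that
$|w_k|\le1\le|w_{k+1}|$. The triple $(w_k,1/w_{k+1},\lambda_k)$, placed in the chart
at the node with index $k$ modulo $7$, gives a point $b(w)\in Y$ within $O(\tau)$ of
$C$. By the gluing that defines $Y$, the map $b$ is holomorphic near the closed
right half-plane with $0$ removed. Put
\[
f(z,w)=Z(b(w),z).
\]
This map is holomorphic near $\overline\Omega\setminus\{0\}$. On $\overline\Omega$
all $|\eta_l|\le1$, so $|f|=O(\tau)$. For $(z,w)\in\partial\Omega\setminus\{0\}$,
the point $(b(w),b(\bar w),y,\bar y)$ lies on $\SS$ modulo $\gamma^7$. Hence
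$\Phi\circ f=\tau^2$ there, by \eqref{target}.

It remains to examine the boundary points $0$ and $\infty$. As $(z,w)$ tends to one
of them, $k(w)\to\pm\infty$, and so $t_k\to0$. Then $y\to0$ and $b(w)$ approaches
$A$. Holomorphic functions on $A=C\times\Delta$ depend only on $s$. Therefore
\[
f(z,w)-g(s_k)\to0,
\]
where $g(s)=(0,0,s)+O(|s|^2)$ is an embedding. Every value of $k$ also occurs at
points of $\partial\Omega$, so $\Phi(g(s_k))\to\tau^2$. Thus $\Phi\circ f$ tends to
$\tau^2$ at every boundary point of the ball.

By \eqref{tk}, $s_k''\to\pm r$ as $k\to\pm\infty$. The vector $s'_k$ turns by the
angle $t_k$ at each step, and these angles tend to zero and have a divergent sum.
So the cluster set of $f$ at each of the two points is the image of a circle under
$g$. In particular $f$ is non-constant. The maximum principle now gives
$\Phi\circ f<\tau^2$ in $\Omega$. Hence $f:\Omega\to D'$ is proper. A Cayley
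transform and a dilation of the target complete the proof of Theorem~\ref{ex}.

\end{document}
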